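\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\C{\mathbb{C}}
\renewcommand\P{\mathbb{P}}
\newcommand\M{\mathcal{M}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Tuning of quadratic rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a quadratic rational map with two superattracting cycles. We prove that if one of the cycles is primitive, then $f$ can be tuned along it by every quadratic polynomial with connected Julia set. If the Julia set of $f$ is a Sierpi\'nski carpet, then both cycles can be tuned independently. The tunings are unique and satisfy uniform a priori bounds, so they form an immersed copy of the whole Mandelbrot set, or of its square.
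\end{abstract}

\tableofcontents

\section{Introduction}

Tuning, introduced by Douady and Hubbard, replaces the Fatou components of a superattracting cycle by copies of a connected filled Julia set. For quadratic polynomials it accounts for the small copies of the Mandelbrot set $\M$ inside itself \cite{DH1,Ha}. Inou and Kiwi \cite{IK} extended the theory to polynomials of higher degree, and Shen and Wang \cite{SW} showed that a primitive hyperbolic polynomial admits all tunings. These works use external rays and puzzles to keep the small Julia sets apart.

For rational maps this tool is not available in general. A postcritically finite tuning can be studied with Thurston's theorem \cite{DH2}, which in degree two reduces its existence to the absence of Levy cycles \cite{R1,T}. But the theorem gives no bound that is uniform in the size of the postcritical set, so one cannot pass to a limit. The \emph{tuning problem} asks whether the tuning by an arbitrary point of $\M$ is realized by a rational map.

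The general results known so far concern parameters near the hyperbolic component of $f$. Epstein \cite{E} proved that a quadratic component with two attracting cycles of period at least two is bounded. Rees \cite{R2} constructed Markov partitions that persist beyond such a component. Dudko and Luo \cite{DL} proved, in every degree, that maps in the closure of a Sierpi\'nski carpet component of disjoint type have quadratic-like restrictions of definite modulus. This realizes the tunings by points of the closed main cardioid. They also report an approach to boundedness announced by Kahn, based on the degeneration around small Julia sets. To our knowledge, the problem for the whole of $\M$ has remained open.

In this article we solve the tuning problem for primitive cycles of quadratic rational maps with two superattracting cycles (see Theorem~\ref{thm:main}). A cycle is primitive if its Fatou components are Jordan domains with disjoint closures. For such a cycle, the tuning by $z^2+c$ exists and is unique for every $c\in\M$, and its quadratic-like restrictions have modulus bounded below independently of $c$. If the Julia set is a carpet, the same holds for both cycles at once and every point of $\M\times\M$. We assume nothing about recurrence, renormalization or local connectivity.

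For instance, Milnor and Tan \cite{Mi} found a quadratic map with critical cycles of periods 3 and 4 whose Julia set is a carpet. By our theorem, one may insert a Cremer polynomial along the first cycle and any infinitely renormalizable polynomial along the second. All the tunings of this map lie in one compact subset of moduli space.

The plan of the proof comes from Selinger's characterization of canonical obstructions \cite{S}. He compares moduli of annuli with those of their preimages, obtains a monotone quantity, and passes to a limit of degenerating surfaces, where the case of equality forces a rigid configuration. In our setting the surface is the complement of the small Julia sets, and it may degenerate along wide rectangles. The limiting Gr\"otzsch inequality says that long paths must have many lifts. The monotone quantity counts pairs of crossings of a path with different small Julia sets of one cycle. Equality would force a periodic arc, which primitivity forbids (Lemma~\ref{lem:loss}).

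We borrow several other ideas. Wide rectangles, their behavior under pullback, and the annular cover around a small Julia set are from Kahn \cite{K}. Arcs that cannot be pulled back indefinitely appear in \cite{DL}. Counting the preimages of a curve that meet a periodic set is the method of Pilgrim and Tan \cite{PT}, and Section~\ref{sec:graphs} adapts the Levy cycle argument of \cite{R1,T}. That section depends on the degree being two, and we do not treat higher degrees or non-primitive cycles.

\section{Basic definitions}
\label{sec:basic}

We write $\P$ for the Riemann sphere. Throughout, $f$ is a quadratic rational map, not conjugate to $z^2$, whose critical points $c_1,c_2$ are periodic and lie in different cycles. Let $P$ be the union of these cycles. Let $Z$ be either the cycle of $c_1$ or all of $P$, and let $r\in\{1,2\}$ be the number of cycles in $Z$. Note that $f$ is injective on $Z$. Constants depend only on $f$ unless we say otherwise.

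\begin{definition}
The set $Z$ is \emph{primitive} if the Fatou components containing the points of $Z$ are Jordan domains with pairwise disjoint closures.
\end{definition}

We assume from now on that $Z$ is primitive. This holds for $Z=P$ if the Julia set of $f$ is a Sierpi\'nski carpet.

A simple closed curve in $\P\sm P$ is \emph{essential} if it has at least two points of $P$ on each side. A \emph{multicurve} $\Gamma$ is a collection of disjoint, pairwise non-isotopic essential curves. It is \emph{completely invariant} if the essential components of its preimage represent exactly the classes in $\Gamma$. The $(\gamma,\delta)$ entry of the \emph{Thurston matrix} $M_\Gamma$ is the sum of $1/\deg(f|\delta')$ over the components $\delta'$ of $f^{-1}(\delta)$ isotopic to $\gamma$.

\begin{theorem}[{\cite{DH2}, \cite[Theorem B.4]{Mc}}]
\label{thm:thurston}
For every multicurve $\Gamma$, the spectral radius of $M_\Gamma$ is less than $1$. In particular, $f$ has no Levy cycle, that is, no multicurve whose classes are cyclically permuted by taking preimages of degree one.
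\end{theorem}

An \emph{arc} is a path with endpoints in $Z$ and interior in $\P\sm P$. Homotopies of arcs are through arcs. An arc is \emph{inessential} if it is homotopic into every neighborhood of some point of $Z$, and \emph{essential} otherwise.

\begin{proposition}
\label{prop:nolevy}
There is no infinite sequence of essential arcs $\alpha_0,\alpha_1,\dots$ in which each $\alpha_{n+1}$ is homotopic to a lift of $\alpha_n$. Every cycle in $Z$ has period at least $3$.
\end{proposition}

\begin{proof}
Represent $\alpha_0$ by an internal ray, a compact path in $\P\sm P$, and another internal ray. By lifting homotopies, we may assume that $f\circ\alpha_{n+1}=\alpha_n$. Since $f$ is hyperbolic, the diameter of the middle part of $\alpha_n$ tends to $0$. By primitivity, for large $n$ the arc $\alpha_n$ lies in a disk neighborhood of one closed Fatou component, and this disk contains only one point of $P$. So $\alpha_n$ is inessential.

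If a critical point $c\in Z$ has period $2$, then every arc joining $c$ and $f(c)$ has a lift joining the same two points, which we have just excluded. If $c$ is fixed, its Fatou component is a completely invariant Jordan domain, and $f$ is conjugate to $z^2$.
\end{proof}

An \emph{arc diagram} is a graph $G\subset\P$ with vertices in $Z$ whose edges are pairwise non-homotopic essential arcs. It has at most $N_0=3|P|$ edges. We set $G_n=f^{-n}(G)$. A \emph{route} of an edge $e$ of $G$ is an edge path in some $G_n$ that is an arc homotopic to $e$.

A \emph{quadratic-like map} is a proper holomorphic map $U'\to U$ of degree two between disks $U'\Subset U$. Its \emph{modulus} is that of $U\sm\overline{U'}$. If its filled Julia set is connected, it is hybrid equivalent to $z^2+c$ for a unique $c\in\M$ \cite{DH1}.

\begin{definition}
\label{def:tuning}
A \emph{tuning} of $f$ along $Z$ is a quadratic rational map $g$ together with disjoint sets $K_x$, $x\in P$, such that the following hold.
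\begin{itemize}
\item[i.] $g(K_x)=K_{f(x)}$, and each of $K_{c_1},K_{c_2}$ contains a critical point of $g$.
\item[ii.] If $x\in Z$ has period $p$, then $K_x$ is the connected filled Julia set of a quadratic-like restriction of $g^p$. If $x\notin Z$, then $K_x$ is a point.
\item[iii.] There is a homotopy $h_s\colon\P\to\P$, $s\in[0,1]$, with $h_s^{-1}(x)=K_x$ for all $x\in P$, such that $f\circ h_1=h_0\circ g$ and $h_0$ is an orientation-preserving homeomorphism from $X=\P\sm\bigcup K_x$ to $\P\sm P$.
\end{itemize}
The hybrid classes in (ii), one for each cycle in $Z$, define the \emph{parameter} $\chi\in\M^r$ of the tuning.
\end{definition}

The map $f$, with the closures of its Fatou components at $Z$, is a tuning with parameter $0$. We normalize tunings so that the critical points are $0\in K_{c_1}$ and $\infty\in K_{c_2}$, and $g(0)=1$. Then $g(z)=(az^2+1)/(bz^2+1)$ with $a\ne b$.

Set $X_n=g^{-n}(X)$. Lifting the homotopy repeatedly gives maps $h_n$ with $f\circ h_{n+1}=h_n\circ g$. The map $h_n$ is a homeomorphism from $X_n$ to $\P\sm f^{-n}(P)$, and it collapses each complementary component $K_y$ of $X_n$ to a point $y\in f^{-n}(P)$. For $t\le n$, the maps $h_t,h_n\colon X_t\to\P\sm f^{-t}(P)$ are properly homotopic. We call $K_y$ an \emph{island} of $X_n$ if $f^n(y)\in Z$, and a \emph{puncture} otherwise.

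\begin{proposition}
\label{prop:stable}
Let $g$ satisfy (i) and (ii), and let $g'$ be close to $g$. Suppose that the perturbed quadratic-like restrictions have connected Julia sets and, if $r=1$, that the second critical point keeps its period. Then $g'$ satisfies (i) and (ii), and it satisfies (iii) if and only if $g$ does.
\end{proposition}

\begin{proof}
Filled Julia sets vary upper semicontinuously, so the perturbed sets $K_x'$ lie in prescribed small disks around the $K_x$. Conditions (i) and (ii) follow. Outside the preimage of these disks, $g'$ is the composition of $g$ with a homeomorphism close to the identity. Condition (iii) depends only on the isotopy class of the covering over the complement of the disks.
\end{proof}

We call $g'$, with these sets $K_x'$, a \emph{continuation} of $g$.

\section{Invariant graphs of quadratic maps}
\label{sec:graphs}

An edge may have many routes in $G_n$. We show that in a disconnected invariant graph these routes can begin in only boundedly many ways.

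\begin{proposition}
\label{prop:graph}
Let $H$ be an arc diagram with components $H_i$, $i\in\mathbb Z/q$, where $q\ge2$ and each component contains an edge. Suppose that every edge of $H_i$ has a route in $f^{-1}(H_{i+1})$. Then $H$ has a vertex $y$ with the following property. Let $e,e'$ be oriented edges of $H$, where $e$ begins in the cycle of $y$, and let $n\ge0$. Then at most one lift of $e'$ by $f^n$ is the first edge of a route of $e$ in $f^{-n}(H)$.
\end{proposition}

\begin{proof}
{\bf Step 1.} We find a completely invariant multicurve $\Gamma$ that is disjoint from $H$ and separates the $H_i$ from each other.

Let $\Gamma_n$ be the set of classes of essential boundary curves of a regular neighborhood of $f^{-n}(H)$. Then $\Gamma_{n+1}$ consists of the essential preimages of $\Gamma_n$. By lifting the homotopies from edges to routes, we can move each curve of $\Gamma_n$ into a small neighborhood of $f^{-n'}(H)$ for any $n'\ge n$. Hence the curves in $\bigcup\Gamma_n$ have zero intersection number with each other and with the edges of $H$. So they form a multicurve, and the sequence $\Gamma_n$ is eventually periodic. Let $\Gamma$ be the union over one period, represented disjointly from $H$.

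For $i\ne j$, the vertices of $H_i$ and $H_j$ lie in different components of $f^{-n}(H)$, and each of these contains an essential arc. A boundary curve separating them is therefore essential. So $\Gamma$ separates $H_i$ from $H_j$.

{\bf Step 2.} We find a set $W$ disjoint from $H$ such that every $f^{-n}(W)$ is connected and contains an essential curve.

The vertices of the tree $T$ dual to $\Gamma$ are the closures of the components of $\P\sm\Gamma$. Let $T'$ be the tree dual to the full preimage of $\Gamma$. To each vertex $W$ of $T$ corresponds a vertex $W'$ of $T'$, isotopic relative to $P$ to $W$ with some disks removed, each containing at most one point of $P$. To an edge $\gamma$ of $T$ corresponds the path in $T'$ formed by the preimage curves isotopic to $\gamma$. This embeds $T$ in $T'$. Composing with $f\colon T'\to T$ gives a continuous self-map of $T$, which has a fixed point.

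Suppose that the fixed point is inside an edge $\gamma$. Then a component of $f^{-1}(\gamma)$ is isotopic to $\gamma$. It has degree two by Theorem~\ref{thm:thurston}, so it is the whole preimage, and we take $W=\gamma$.

Suppose that the fixed point is a vertex $W$. If $f\colon W'\to W$ had degree one, it would permute the classes of the boundary curves of $W$ and give a Levy cycle. Thus $W'=f^{-1}(W)$. A disk with at most one point of $P$ lifts to disks of the same kind. By induction, $f^{-n}(W)$ is isotopic to $W$ with such disks removed. If $W$ contained $H_i$, then $W'$ would contain the routes of its edges, since they are essential and avoid $f^{-1}(\Gamma)$. Then $W$ would meet $H_{i+1}$, contrary to Step~1.

{\bf Step 3.} Let $O$ be the component of $\P\sm H$ containing $W$, and let $y$ be a vertex on $\partial O$. Every component of $f^{-n}(O)$ meets $f^{-n}(W)$. So $f^{-n}(O)$ is connected and contains an essential curve.

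Suppose that two routes of $e$ begin with different lifts of $e'$. Let $y_0$ be their initial point. We may replace $n$ by $n+k$: substitute for each edge of $H$ a fixed route in $f^{-k}(H)$, and lift these substitutions. The new first edges are again different lifts of one edge. So we may assume that $f^n(y_0)=y$.

Lift both routes to the universal cover of $\P\sm P$ so that they run from a cusp $\xi_0$ to the same cusp $\xi_1\ne\xi_0$. A small horodisk at $\xi_0$ covers a punctured neighborhood of $y$. The two initial germs have the same image, so between them lies a sector over $O$. Take a path in $f^{-n}(O)\sm P$ that leaves $y_0$ through this sector and then runs forever around an essential curve. Its lift joins $\xi_0$ to a boundary point that is not a cusp. It is disjoint from the two lifted routes and separates them. Hence they cannot both end at $\xi_1$, a contradiction.
\end{proof}

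\section{Counting lifts of a path}
\label{sec:count}

Fix an arc diagram $G$. We parametrize edge paths by intervals with integer endpoints, one unit interval for each edge. An edge path in $G_t$ with endpoints in $Z$ is cut by its visits to $Z$ into arcs, which we call its \emph{pieces}. The path is \emph{admissible} if every essential piece is homotopic to an edge of $G$.

\begin{definition}
A \emph{tree of lifts} is a finite rooted tree with an admissible path $\beta_u$ in $G_t$ for each node $u$ of depth $t$, such that:
\begin{itemize}
\item[a.] the domain of every $\beta_u$ contains $[0,1]$;
\item[b.] if $v$ is a child of $u$, then $f\circ\beta_v$ is a restriction of $\beta_u$;
\item[c.] different nodes of the same depth traverse different edges on every unit interval where both paths are defined.
\end{itemize}
\end{definition}

Each node has at most two children. Let $\ell(u)$ be the number of essential pieces of $\beta_u$, and let $S_t$ be the sum of $\ell(u)^2$ over the nodes of depth $t$. The goal of this section is the following estimate.

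\begin{theorem}
\label{thm:count}
There are $C_0>0$ and $\theta<1$, independent of $G$, such that $S_n\le C_0\theta^nS_0$ for every tree of lifts and every $n$.
\end{theorem}

We first discard the inessential pieces. Group the integers $i$ with $\beta_u(i)\in Z$ into maximal blocks connected by inessential pieces. From each block choose its largest non-positive element if it has one, and its smallest element otherwise. The chosen integers are the \emph{marks} of $u$.

An interval between consecutive marks is a \emph{link}. It contains exactly one essential piece, so it determines an edge of $G$, and $u$ has $\ell(u)$ links. A link is a \emph{loop} if $\beta_u$ takes the same value at its two ends.

\begin{lemma}
\label{lem:marks}
Let $v$ lie $N$ levels below $u$.
\begin{itemize}
\item[i.] Every mark of $v$ is a mark of $u$.
\item[ii.] If $a$ is a mark of two children of $u$, then $\beta_u(a)$ is a critical value of $f$.
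\item[iii.] The edge of a link $I$ of $v$ has a route in $G_N$ whose edges are lifts of the edges of successive links of $u$ inside $I$. A link of $u$, together with a lift of its edge, occurs in this way for at most one pair $(v,I)$.
\item[iv.] Every link of $v$ contains at least $2^{\lfloor N/N_0\rfloor}$ links of $u$.
\end{itemize}
\end{lemma}

\begin{proof}
An inessential piece of $\beta_u$ lifts to a closed path, which is an inessential arc if it is based in $Z$. If a mark of $v$ were not a mark of $u$, an inessential piece of $\beta_u$ would join it to an integer that takes precedence over it. By (a), this piece lies in the domain of $\beta_v$, and we get a contradiction. This proves (i).

In (ii), both children send $a$ to the unique preimage of $\beta_u(a)$ in $Z$. By (a) and (c), they traverse different lifts of one edge next to $a$. So this preimage is critical.

The essential piece in $I$ is a lift of a concatenation of pieces of $\beta_u$. Lift the homotopies that carry the essential ones to edges of $G$ and contract the others. This gives the route in (iii). By (c), different nodes contain different lifts of a piece, and these are carried to different lifts of its edge.

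If an interval were a link of $N_0+1$ successive nodes, then by (iii) each of the corresponding edges would be homotopic to a lift of the previous one. Two of them would coincide, contradicting Proposition~\ref{prop:nolevy}. Iterating gives (iv).
\end{proof}

Two marks $a,b$ of $u$ form a \emph{mixed pair} if $\beta_u(a)$ and $\beta_u(b)$ are different points of the same cycle. Let $\Psi(u)$ be the number of mixed pairs, and let $\Psi_t$ be its sum over depth $t$. Each cycle contains only one critical value. By Lemma~\ref{lem:marks}, a mixed pair therefore passes to at most one child, and
\[
\Psi_{t+1}\le\Psi_t\le S_t .
\]
The next lemma shows that this monotone quantity drops by a definite proportion when many mixed pairs are close together.

\begin{lemma}
\label{lem:loss}
For every $D$ there is $C_D$ with the following property. Suppose that there are $k$ intervals with disjoint interiors, each made of at most $D$ links of $u$ and containing a mixed pair. Then
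\[
\Psi(u)-\sum_v\Psi(v)\ge k^2/C_D,
\]
where $v$ ranges over the nodes $DN_0$ levels below $u$.
\end{lemma}

\begin{proof}
Choose a mixed pair in each interval. By Lemma~\ref{lem:marks}(iv), none of them survives for $DN_0$ levels. For a chosen pair, let $u'$ be the last node of which both members are marks. Name them $a,b$ so that $b$ passes to at most one child of $u'$. Then $a$ is not a mark of that child.

Sort the chosen pairs according to $u'$, the points $\beta_{u'}(a)$ and $\beta_{u'}(b)$, and the child that receives $b$, if any. The number of classes is bounded in terms of $D$. If $(a,b)$ and $(a',b')$ are in the same class, then $\{a,b'\}$ is a mixed pair of $u'$ that passes to no child. Each mark lies in at most two of the intervals, so a class of size $k'$ accounts for at least $k'^2/4$ lost pairs. Apply this to the largest class.
\end{proof}

It remains to deal with links that contain no mixed pairs. Let $v$ lie $N$ levels below $u$, let $I=[a,b]$ be a link of $v$, and put $Y=\{\beta_v(a),\beta_v(b)\}$. We call $I$ \emph{pure over $u$} if $Y$ contains at most one point of each cycle and $\beta_u$ sends all marks of $u$ in $I$ into $f^N(Y)$. Let $\ell^\circ(v)$ be the number of such links.

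\begin{lemma}
\label{lem:pure}
There are numbers $\eta(N)\to0$ such that $\sum_v\ell^\circ(v)^2\le\eta(N)\,\ell(u)^2$, where $v$ ranges over the nodes $N$ levels below $u$.
\end{lemma}

\begin{proof}
Since $\ell(v)\le2^{-\lfloor N/N_0\rfloor}\ell(u)$, it suffices to prove that $\sum_v\ell^\circ(v)\le C\ell(u)$ with $C$ independent of $N$.

For $Y\subset Z$, let $E^0(Y)$ be the set of edges of $G$ with both ends in $Y$. Let $E^{k+1}(Y)$ consist of those that have a route in $f^{-1}(E^k(f(Y)))$. These sets decrease with $k$. They all stabilize, to sets $E(Y)$, by time $k_0=2^{|Z|}N_0$. We may assume that $N>k_0$.

Let $I$ be a pure link of $v$, with edge $e$ and set of endpoints $Y$. By Lemma~\ref{lem:marks}(iii) and induction, the ancestor of $v$ that lies $k$ levels below $u$ has all its edges inside $I$ in $E^k(f^{N-k}(Y))$. In particular, $e\in E(Y)$. Let $H$ be the union of the sets $E(f^t(Y))$, $t\ge0$. It is determined by $e$.

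We check that Proposition~\ref{prop:graph} applies to $H$. If $Y$ is a point of period $p$, then $H$ has $p\ge3$ components, one at each point of the cycle. Otherwise $Y=\{x,x'\}$, with periods $p,p'$, and $H$ joins $f^t(x)$ to $f^t(x')$ by an edge for every $t$. Then $H$ has $q=\gcd(p,p')$ components, which are cyclically permuted. If $q=1$, then $H$ contains the complete bipartite graph $K_{p,p'}$, which is not planar because $p,p'\ge3$. So $q\ge2$.

In both cases $e$ has an end in the cycle of the vertex $y$ given by the proposition. Orient $e$ to begin there. Let $u'$ be the ancestor of $v$ that lies $k_0$ levels below $u$. Lemma~\ref{lem:marks}(iii), applied to $v$ and $u'$, gives a route of $e$ in $f^{-(N-k_0)}(H)$. Its first edge lies over an oriented link of $u'$. By Proposition~\ref{prop:graph}, this link and $e$ determine the first edge, and hence $(v,I)$. There are at most $2^{k_0}$ choices of $u'$, at most $2\ell(u)$ oriented links, and at most $2N_0$ oriented edges $e$.
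\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $\ell^*(u)$ count the links that are not loops, and let $S^*_t$ be the sum of $\ell^*(u)^2$ over depth $t$. Let $v$ lie $N$ levels below $u$. A link of $v$ that is not pure contains a link of $u$ that is not a loop. So $\ell(v)\le\ell^\circ(v)+\ell^*(u)$, and
\begin{equation}
\label{eq:S}
S_{t+N}\le2\eta(N)S_t+2^{N+1}S^*_t .
\end{equation}

A link of $v$ that is neither pure nor a loop contains a mixed pair of $u$, because among any three points of $Z$ two are in the same cycle. At most $\ell(u)/D$ links of $v$ contain more than $D$ links of $u$. Lemmas~\ref{lem:loss} and~\ref{lem:pure} now give
\begin{equation}
\label{eq:Sstar}
S^*_{t+N}\le3\bigl(\eta(N)+2^ND^{-2}\bigr)S_t+3\cdot2^NC_D\,(\Psi_t-\Psi_{t+DN_0}).
\end{equation}

Use (\ref{eq:S}) with $N=N_1$, where $2\eta(N_1)\le1/2$. In (\ref{eq:Sstar}), choose $N$ and then $D$ so that the coefficient of $S_t$ is at most $2^{-N_1-3}$. Put $\Sigma_t=\sum_{s\ge t}S_s$ and $\Sigma_t^*=\sum_{s\ge t}S_s^*$. We sum both inequalities, using $S_{s+1}\le2S_s$ and $S^*_s\le S_s$ for the initial terms. The terms with $\Psi$ telescope, and we get
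\[
\Sigma_t\le CS_t+\tfrac12\Sigma_t+2^{N_1+1}\Sigma^*_t,\qquad
\Sigma^*_t\le CS_t+2^{-N_1-3}\Sigma_t .
\]
Hence $\Sigma_t\le C_0S_t$ for all $t$ and some $C_0>1$. It follows that $\Sigma_{t+1}\le(1-1/C_0)\Sigma_t$, which proves the theorem.
\end{proof}

\section{A priori bounds for tunings}
\label{sec:bounds}

Let $g$ be a tuning. An \emph{arc} in $X_t$ is a proper path whose ends tend to islands. It is \emph{inessential} if it is properly homotopic into every neighborhood of an island.

Doubling $X_t$ across the ideal boundary at its islands gives a hyperbolic surface of finite area. We call the restriction of its metric to $X_t$ the \emph{intrinsic metric}. An essential arc is \emph{short} if its intrinsic length is less than $\operatorname{arcsinh}1$.

By Lemma~\ref{lem:rect}, the short arcs of $X_t$ run through finitely many disjoint conformal rectangles $(0,w_R)\times(0,1)$, and these are the lifts of the rectangles of $X$. Choose a vertical segment in each rectangle of $X$. The images of these segments under $h_0$ form an arc diagram $G$, and the rectangles of $X_t$ correspond to the edges of $G_t$. Let $w(g)$ be the sum of the widths $w_R$ of the rectangles of $X$.

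\begin{theorem}
\label{thm:arcs}
The total width $w(g)$ is bounded over all tunings $g$.
\end{theorem}

\begin{proof}
Suppose that $w_m=w(g_m)\to\infty$. We omit $m$ from the notation for surfaces and graphs. Fix $n\ge2$ with $64C_0n\theta^n<1/2$.

{\bf Step 1. Itineraries.} A \emph{leaf} is an upward vertical segment of a rectangle of $X$. We measure sets of leaves by horizontal length divided by $w_m$, so the total measure is $1$. By the Cauchy--Schwarz inequality, every conformal metric $\rho$ on $\P$ satisfies
\begin{equation}
\label{eq:LA}
\int(\text{$\rho$-length of }\sigma)^2\,d\sigma\le\operatorname{area}(\rho)/w_m .
\end{equation}

A leaf $\sigma$ that misses the punctures of $X_n$ meets each $X_t$, $t\le n$, in a union of arcs. Finitely many of them are essential, and between two consecutive essential ones $\sigma$ meets only one island. Call $\sigma$ \emph{good} if:
\begin{itemize}
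\item for every $t\le n$, all essential components of $\sigma\cap X_t$ are short;
\item each essential component of $\sigma\cap X_n$ has horizontal extent at most $\sqrt{w_m}$ in its rectangle;
\item $\sigma\cap X_n$ has fewer than $2^n$ essential components.
\end{itemize}
Apply (\ref{eq:LA}) to the intrinsic metrics, whose areas do not depend on $m$, and to the flat metric on the rectangles of $X_n$, whose area is $2^nw_m$. The first two conditions fail on a set of measure $O(1/w_m)$, and the third on a set of measure at most $2^{-n}+o(1)$. So the good leaves have measure at least $1/2$ for large $m$.

A \emph{strand} of level $t$ is a vertical segment of a rectangle of $X_t$, with either orientation. It starts at an island, which we regard as a vertex of $G_t$. The strands starting at one vertex are cyclically ordered. Pass to a subsequence along which the ratios $w_R/w_m$ converge and the finite combinatorial data are constant for $t\le n$. These data are the abstract graphs $G_t$, their cyclic orders, and the maps between them.

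After rescaling by $1/w_m$, the space of strands of level $t$ converges to a disjoint union $\Omega_t$ of closed intervals, one for each oriented edge. Some intervals may be points. We map the strands for $g_m$ affinely to $\Omega_t$, and we call points of $\Omega_t$ strands too. The length of $\Omega_0$ is $2$. Reversal of orientation is denoted by $x\mapsto\bar x$. The dynamics induces maps $f\colon\Omega_{t+1}\to\Omega_t$ that are isometric on each interval.

The essential components of $\sigma\cap X_n$ give each good leaf an \emph{itinerary} $(x_1,\dots,x_k)\in\Omega_n^k$, with $k<2^n$. Here $x_j$ records the direction of the $j$-th component and the position where it first reaches height $1/2$. Along a further subsequence, the distributions of the itineraries converge weakly to a measure $\nu$ of mass at least $1/2$.

{\bf Step 2. The limiting Gr\"otzsch inequality.} Let $\phi\ge0$ be continuous on $\Omega_n$ and invariant under reversal. Put the metric $\phi\,|dz|$ on the rectangles of $X_n$. The $j$-th component of a good leaf has length at least $\phi(x_j)-o(1)$. So (\ref{eq:LA}) gives $\int(\sum_j\phi(x_j))^2\,d\nu\le\int\phi^2$. By monotone convergence this holds for indicators of open sets. By outer regularity, every measurable $B\subset\Omega_n$ satisfies
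\begin{equation}
\label{eq:Gr}
\int\bigl(\#\{j: x_j\in B\text{ or }\bar x_j\in B\}\bigr)^2\,d\nu\le2|B| .
\end{equation}

{\bf Step 3. Passages through an island do not cross.} For an itinerary in the support of $\nu$, the strands $f^{n-t}(\bar x_j)$ and $f^{n-t}(x_{j+1})$ start at the same vertex. If they are different, we call this unordered pair a \emph{chord} of level $t$. We claim that two chords at the same vertex are never linked in the cyclic order.

Let $K$ be the island at this vertex. Glue $K$ to the annular cover of $X_t$ associated with a curve around $K$. The result is a conformal disk $V$ with a holomorphic immersion $V\to\P$. Each oriented rectangle starting at $K$ lifts to a rectangle from $K$ to the ideal boundary $\partial V$. These lifts are disjoint, so the strands reach $\partial V$ in their cyclic order. If two chords were linked, small neighborhoods of their four strands would give disjoint arcs $I,I',J,J'$ of $\partial V$, in this order.

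The first chord comes from the support of $\nu$. So for large $m$ there is a set of good leaves of definite measure whose $j$-th and $(j+1)$-st components are close to $x_j$ and $x_{j+1}$. Take the part of such a leaf that begins with the first of these components and ends with the second, and apply $g_m^{n-t}$. Between the two components the image runs in $K$ and along inessential arcs. It therefore lifts to a path in $V$ from $I$ to $J$.

Consider a metric on $V$ in which all paths from $I$ to $J$ have length at least $1$. Push its area form forward to $\P$, and pull it back by $g_m^{n-t}$. The area is multiplied by $2^{n-t}$, and each of our leaves has length at least $1$. By (\ref{eq:LA}), the modulus of the family of paths from $I$ to $J$ tends to infinity. The same holds for $I'$ and $J'$. But the product of these two moduli is at most $1$. This proves the claim.

{\bf Step 4. Unique continuation.} Only countably many strands belong to more than one chord. Indeed, take three disjoint intervals from a countable base. By Step~3, at most one point of the first is joined by chords to both of the others. Also, only finitely many chords $\{a,b\}$ of level $n$ have $f^n(a)=f^n(b)$, since two such chords between the same two intervals of $\Omega_n$ are linked.

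By (\ref{eq:Gr}), almost every itinerary avoids these countable sets, their preimages and their reversals. We call such itineraries in the support of $\nu$ \emph{generic}.

Write $\mathsf s_t(x)=x'$ if $\{\bar x,x'\}$ is a chord of level $t$ and neither of its strands belongs to another chord. The partial map $\mathsf s_t$ is injective, and $\mathsf s_t(x)=x'$ implies $\mathsf s_t(\bar x')=\bar x$. In a generic itinerary, either $x_{j+1}=\bar x_j$, or $f^{n-t}(x_{j+1})=\mathsf s_t(f^{n-t}(x_j))$ for all $t\le n$.

So the itinerary is a walk on the integers, starting at $0$, in which the step from $i-1$ to $i$ is the strand $y_i=\mathsf s_n^{i-1}(x_1)$. Since leaves lie in $X$, the walk is at a vertex in $Z$ only at its beginning and at its end. Since leaves are essential, it does not end at $0$. Hence it ends at some $L\ge1$ and stays in $[0,L]$. We call $(y_1,\dots,y_L)$ the \emph{chain} of the itinerary. Every strand of the chain occurs in the itinerary, and $L<2^n$.

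For large $m$, the image of a chain under $f^{n-t}$ is an admissible path in $G_t$. To see this, choose a good leaf $\sigma$ that crosses the same sequence of rectangles as the itinerary. A part of the chain between consecutive vertices in $f^{-(n-t)}(Z)$ is obtained from a part of the walk by removing backtracking. That part of the walk is the itinerary of one component of $\sigma\cap X_{n-t}$, and is homotopic to its $h_n$-image. The component is inessential or short, and so is its image in $X$.

{\bf Step 5. Counting.} For $0\le i<n$, let $\mathcal I_i$ be the set of generic itineraries with $2^i\le L<2^{i+1}$. Let $B_i\subset\Omega_n$ be the set of strands of their chains. It is a finite union of projections of Borel sets, so it is measurable.

Fix $x\in\Omega_0$ with $B_i\cap f^{-n}(x)\neq\emptyset$. For each $y$ in this set, choose a chain from $\mathcal I_i$ through $y$, parametrized so that $y$ occupies $[0,1]$. Form the tree whose nodes of depth $t$ are the strands $u=f^{n-t}(y)$. The images of the chains belonging to a node $u$ agree on their common domains, because they are orbits of $\mathsf s_t$. Let $\beta_u$ be their union, regarded as an edge path for one large $m$.

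Each piece of $\beta_u$ is a piece of one of these images, so $\beta_u$ is admissible. Since $\mathsf s_t$ is injective, different nodes of depth $t$ have different strands at every common position. These strands lie over the same point of $\Omega_0$, so they belong to different edges. Thus we have a tree of lifts.

Its root has at most $2^{i+2}$ edges, and each node of depth $n$ has $\ell=1$. By Theorem~\ref{thm:count},
\[
\#\bigl(B_i\cap f^{-n}(x)\bigr)\le16\,C_0\theta^n4^i .
\]
Integrating over $x$ gives $|B_i|\le32\,C_0\theta^n4^i$. By (\ref{eq:Gr}), $\nu(\mathcal I_i)\le64\,C_0\theta^n$. Summing over $i$ gives $1/2\le64\,C_0n\theta^n$, contrary to the choice of $n$.
\end{proof}

A \emph{collar} of an island of $X_t$ is an annulus in $X_t$ that has the island as one of its complementary components. By Theorem~\ref{thm:arcs} and Lemma~\ref{lem:rect}, the islands of $X$ have disjoint collars of modulus at least some $\mu_0>0$. These lift to collars in $X_t$ of modulus at least $2^{-t}\mu_0$. We can now exclude short closed curves by the argument of \cite{DH2}.

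\begin{proposition}
\label{prop:curves}
There is $l_0>0$ such that, for every tuning, all closed geodesics in the complete hyperbolic metric of $X$ have length at least $l_0$.
\end{proposition}

\begin{proof}
Fix a universal $\eps>0$ such that primitive closed geodesics shorter than $\eps$ are simple and disjoint. Let $\Gamma$ be the set of these geodesics in $X$. Under $h_0$, each becomes an essential curve or a curve around one point of $Z$. Define $M_\Gamma$ by the same formula as before.

Curves around one point have no essential preimages, so $M_\Gamma$ is block triangular. The essential block has spectral radius less than $1$ by Theorem~\ref{thm:thurston}. So does the other block, because each cycle contains a critical point. Only finitely many matrices can occur. Hence there is $n$, depending only on $f$, such that the row sums of $M_\Gamma^n$ are at most $1/2$.

Suppose that $\Gamma\neq\emptyset$. Let $\gamma$ be its shortest curve, and let $M=\pi/l(\gamma)$. Choose a coordinate in which $0$ and $\infty$ lie outside $X$, on different sides of $\gamma$. By the Collar Lemma and Teichm\"uller's modulus theorem, $X$ contains a round annulus centered at $0$, homotopic to $\gamma$, of modulus at least $M-C$.

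An island of $X_n$ that meets this annulus forms with its collar a disk in $\C\sm\{0\}$, in which it has bounded hyperbolic diameter. By Koebe's theorem, $\log|z|$ has bounded oscillation on the island. Remove all concentric circles that meet $\P\sm X_n$. We are left with boundedly many annuli, pairwise non-homotopic in $X_n$, of total modulus at least $M-C'$. Thus
\[
M-C'\le\sum\pi/l(\gamma'),
\]
where the $\gamma'$ are the corresponding geodesics of $X_n$, all isotopic to $\gamma$ in $X$.

The terms with $l(\gamma')\ge\eps$ have bounded sum. If $l(\gamma')<\eps$, then each $g^j(\gamma')$ is a simple geodesic of $X_{n-j}$ shorter than $\eps$. It bounds neither a disk nor a punctured disk in $X$, since otherwise $\gamma'$ would. So it is isotopic in $X$ to a curve of $\Gamma$. Moreover, $\pi/l(\gamma')\le M/\deg(g^n|\gamma')$. These terms therefore add up to at most $M$ times a row sum of $M^n_\Gamma$. We obtain $M\le M/2+C''$.
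\end{proof}

\begin{theorem}[A Priori Bounds]
\label{thm:compact}
There is $\mu>0$ such that the quadratic-like restrictions of every tuning can be chosen with modulus at least $\mu$. Every sequence of normalized tunings has a subsequence that converges to a tuning $g$ and consists of continuations of $g$.
\end{theorem}

\begin{proof}
The first statement follows from Theorem~\ref{thm:arcs}, Proposition~\ref{prop:curves} and Lemma~\ref{lem:ql}.

We claim that the islands of $X_1$ have definite spherical diameter, and that the components of $\P\sm X_1$ are at definite distance from each other. The points $0,1,\infty$ lie in three different components. An island of definite diameter is kept away from all other components by its collar. So if the claim failed, then along some sequence of tunings a collection of components would shrink to a point, while at least two others stayed away. The collection would include an island or two punctures. Then $X_1$, and hence $X$, would have arbitrarily short closed geodesics. This proves the claim.

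In particular, for a sequence $g_m$ the preimages of $0$, $1$ and $\infty$ stay apart. So a subsequence converges to a quadratic map $g$. Quadratic-like maps with connected Julia set and modulus at least $\mu$ form a compact space up to affine conjugacy \cite[Theorem 5.8]{Mc}. By the claim, no rescaling is needed. So along a further subsequence the restrictions given by Lemma~\ref{lem:ql} converge to quadratic-like restrictions of iterates of $g$, with connected Julia sets.

The ranges of these restrictions are disjoint and avoid the limits of the punctures, which remain distinct. Thus $g$ satisfies (i) and (ii) of Definition~\ref{def:tuning}. A quadratic-like restriction of a quadratic-like map has the same filled Julia set, so $g_m$ is a continuation of $g$ for large $m$. By Proposition~\ref{prop:stable}, $g$ is a tuning.
\end{proof}

\section{Existence and uniqueness of tunings}
\label{sec:main}

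Uniqueness follows from the usual pullback argument.

\begin{proposition}
\label{prop:unique}
Two normalized tunings with the same parameter coincide.
\end{proposition}

\begin{proof}
Let $g$ and $\tilde g$ be the tunings. Choose a conjugacy $\phi$ near $\bigcup K_x$ that is hybrid near the islands and conformal near the punctures. Extend it to a quasiconformal map $\psi_0$ in the homotopy class of $\tilde h_0^{-1}\circ h_0$. By (iii), $\psi_0$ has a lift $\psi_1$, with $\tilde g\circ\psi_1=\psi_0\circ g$, that is isotopic to $\psi_0$ on $X$.

Relative to small neighborhoods of the $K_x$, the two maps differ by twists about the $K_x$. The twist $t_x$ is an integer if $x$ is not critical, and lies in $\frac12\mathbb Z$ otherwise. Adding $k_x$ full twists to $\psi_0$ about each $K_x$ changes $t_x$ to $t_x+k_{f(x)}/\deg_xf-k_x$. Each cycle has total degree two, so we can choose integers $k_x$ for which all these numbers vanish.

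Successive lifts $\psi_n$ now have bounded dilatation. They stabilize on the preimages of the islands and on the basin of the punctures. These sets contain the Fatou set and have dense union, so $\psi_n$ converges to a quasiconformal conjugacy $\psi$. Its Beltrami coefficient vanishes almost everywhere on these sets.

If $\psi$ were not conformal, $g$ would have an invariant line field on the rest of its Julia set. By \cite[Theorem 3.17]{Mc}, either $g$ is a flexible Latt\`es map, or almost every orbit in the Julia set tends to the postcritical set. The first is impossible in degree two. In the second case, such an orbit eventually stays in the domains of the quadratic-like restrictions, and so lands in an island. Hence $\psi$ is conformal, and by the normalization it is the identity.
\end{proof}

We use three results of Douady and Hubbard \cite[Chapters II and IV]{DH1} on analytic families of quadratic-like maps.
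\begin{itemize}
\item The hybrid class extends locally to a continuous function $\chi$ with values in $\C$, and $\chi^{-1}(\M)$ is the connectedness locus.
\item For $c\in\M$, the fiber $\chi^{-1}(c)$ is an analytic set.
\item If the base is a disk and $\chi$ is not constant, then every point of $\chi^{-1}(\M)$ is isolated in its fiber, and $\chi$ has positive local degree there.
\end{itemize}

\begin{theorem}[Tuning Theorem]
\label{thm:main}
Let $f$ be a quadratic rational map, not conjugate to $z^2$, with two superattracting cycles. Let $Z$ be a primitive union of $r\in\{1,2\}$ of them. Then:
\begin{itemize}
\item for every $c\in\M^r$ there is a unique normalized tuning $g_c$ of $f$ along $Z$ with parameter $c$;
\item the map $c\mapsto g_c$ is continuous and locally injective;
\item the quadratic-like restrictions of $g_c$ can be chosen with modulus at least $\mu(f)>0$.
\end{itemize}
\end{theorem}

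\begin{proof}
Let $\mathcal A\subset\M^r$ be the set of parameters of tunings. It contains $0$. It is closed by Theorem~\ref{thm:compact} and the continuity of $\chi$. Let $g$ be a tuning with parameter $c$. By Proposition~\ref{prop:stable}, all continuations of $g$ are tunings.

{\bf Case I.} Suppose that $r=1$. The normalized maps near $g$ for which $\infty$ keeps its period form an analytic set of positive dimension. Take a non-constant holomorphic disk through $g$ in this set. By Proposition~\ref{prop:unique}, $\chi$ is not constant on it. So $\chi$ has positive local degree at $g$, and its image contains a neighborhood of $c$. Hence $\mathcal A$ is open in $\M$. Since $\M$ is connected, $\mathcal A=\M$.

{\bf Case II.} Suppose that $r=2$. Write $c=(c',c'')$ and $\chi=(\chi',\chi'')$. The map $g$ is not isolated in the analytic set $\{\chi'=c'\}$. Indeed, take a small linear disk through $g$. Either $\chi'$ is constant on it, or it has positive local degree at $g$, and then it takes the value $c'$ on all nearby parallel disks.

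So $\{\chi'=c'\}$ contains a non-constant holomorphic disk through $g$. By Proposition~\ref{prop:unique}, $\chi''$ is not constant on it. As in Case~I, $\mathcal A$ meets $\{c'\}\times\M$ in an open and closed set, and so contains it. By symmetry, $\mathcal A$ contains every set $\M\times\{c''\}$ that it meets. Thus $\mathcal A=\M\times\M$.

Uniqueness is Proposition~\ref{prop:unique}, and the bound on the modulus is part of Theorem~\ref{thm:compact}. These two results also show that if $c_m\to c$, then $g_{c_m}\to g_c$, and $g_{c_m}$ is eventually a continuation of $g_c$. So $c\mapsto g_c$ is continuous, and it has the local left inverse $\chi$.
\end{proof}

\appendix

\section{Rectangles and short arcs}

The following is a form of the Collar Lemma (compare the canonical rectangles of \cite{K}).

\begin{lemma}
\label{lem:rect}
Let $g$ be a tuning.
\begin{itemize}
\item[i.] To each homotopy class of short arcs in $X_t$ corresponds a conformal rectangle $(0,w_R)\times(0,1)$ in $X_t$, whose vertical segments belong to that class. The rectangles are disjoint. Every short arc lies in its rectangle and joins the horizontal sides.
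\item[ii.] The rectangles of $X_t$ are the components of the preimages of those of $X$.
\item[iii.] The islands of $X$ have disjoint collars whose moduli are bounded below in terms of an upper bound for $w(g)$.
\end{itemize}
\end{lemma}

\begin{proof}
A class of short arcs contains a geodesic orthogonal to the boundary, of length $l<\operatorname{arcsinh}1$. Its double is a primitive closed geodesic of length $2l$. Such geodesics are simple, and their neighborhoods of radius $\operatorname{arcsinh}(1/\sinh l)$ are disjoint annuli \cite[Chapter 4]{B}. Each annulus is symmetric, and its half in $X_t$ is the rectangle.

A loop of length $2l'$ that is homotopic to the closed geodesic and reaches distance $s$ from it satisfies $\sinh l'\ge\sinh l\cosh s$. So the double of a short arc lies in the annulus. This proves (i). Statement (ii) holds because $g^t$ is an isometric covering for the intrinsic metrics.

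The width $w_R$ tends to infinity as $l\to0$. So a bound on $w(g)$ gives a lower bound $2s$ for the lengths of essential arcs. The $s$-neighborhoods of the boundary geodesics are then disjoint annuli. Their total area is at most $2\pi(|P|-2)$, which bounds the lengths of the boundary geodesics. This proves (iii).
\end{proof}

\section{Collars and quadratic-like maps}

The next lemma is known in other forms (see \cite{K}). We include a proof.

\begin{lemma}
\label{lem:ql}
Suppose that the islands of $X$ have disjoint collars of modulus at least $\mu_0$, and that the closed geodesics of $X$ have length at least $l_0$. Then each $K_x$, with $x\in Z$ of period $p$, is the filled Julia set of a quadratic-like restriction $g^p\colon U_x'\to U_x$ of modulus at least $\mu(\mu_0,l_0)>0$. The disks $U_x$ are disjoint and contain no punctures of $X$.
\end{lemma}

\begin{proof}
Let $\pi\colon A\to X$ and $\pi'\colon A'\to X_p$ be the annular covers associated with a curve around $K_x$. Write $A=\{1<|z|<R^2\}$ and $A'=\{1<|z|<R\}$, with the unit circle at $K_x$, so that $g^p$ lifts to $z^2$. By the hypotheses, $\log R$ is bounded above and away from $0$.

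The inclusion $X_p\subset X$ lifts to $\iota\colon A'\to A$. It extends by reflection to the doubles of these annuli across the unit circle, and it is a homeomorphism of the circle. In the hyperbolic metrics of the doubles, $z^2$ is a local isometry. So the derivative of $\iota$ has mean $1/2$ along the circle, which has bounded length. By the Schwarz lemma and normality, the derivative is at most some $\lambda(\mu_0,l_0)<1$ within distance $1$ of the circle.

Let $A(s)\subset A$ and $A'(s)\subset A'$ be the sets of points at distance less than $s$ from the circle. By Gr\"otzsch's modulus theorem, the lift of the collar of $K_x$ contains $A(s)$ for a definite $s\le1$. Put $U_x=K_x\cup\pi(A(s))$. The component of $g^{-p}(U_x)$ containing $K_x$ is
\[
U_x'=K_x\cup\pi'(A'(s))\subset K_x\cup\pi(A(\lambda s)).
\]
So $g^p\colon U'_x\to U_x$ is quadratic-like with definite modulus. It multiplies the distance to the circle by at least $1/\lambda$, so every point of $U_x'\sm K_x$ escapes.
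\end{proof}

\begin{thebibliography}{DH2}

\bibitem[B]{B} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[DH1]{DH1} A. Douady and J. H. Hubbard, On the dynamics of polynomial-like mappings, \emph{Ann. Sci. \'Ecole Norm. Sup.} 18 (1985), 287--343.

\bibitem[DH2]{DH2} A. Douady and J. H. Hubbard, A proof of Thurston's topological characterization of rational functions, \emph{Acta Math.} 171 (1993), 263--297.

\bibitem[DL]{DL} D. Dudko and Y. Luo, Sierpinski carpet hyperbolic components of disjoint type are bounded, arXiv:2509.25658.

\bibitem[E]{E} A. Epstein, Bounded hyperbolic components of quadratic rational maps, \emph{Ergodic Theory Dynam. Systems} 20 (2000).

\bibitem[Ha]{Ha} P. Ha\"issinsky, Modulation dans l'ensemble de Mandelbrot, in \emph{The Mandelbrot set, theme and variations}, Cambridge Univ. Press, 2000.

\bibitem[IK]{IK} H. Inou and J. Kiwi, Combinatorics and topology of straightening maps I: compactness and bijectivity, \emph{Adv. Math.} 231 (2012).

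\bibitem[K]{K} J. Kahn, A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics, arXiv:math/0609045.

\bibitem[Mc]{Mc} C. McMullen, \emph{Complex dynamics and renormalization}, Princeton Univ. Press, 1994.

\bibitem[Mi]{Mi} J. Milnor, Geometry and dynamics of quadratic rational maps, with an appendix by J. Milnor and Tan Lei, \emph{Experiment. Math.} 2 (1993).

\bibitem[PT]{PT} K. Pilgrim and Tan Lei, Combining rational maps and controlling obstructions, \emph{Ergodic Theory Dynam. Systems} 18 (1998).

\bibitem[R1]{R1} M. Rees, A partial description of parameter space of rational maps of degree two: Part I, \emph{Acta Math.} 168 (1992).

\bibitem[R2]{R2} M. Rees, Persistent Markov partitions for rational maps, preprint.

\bibitem[S]{S} N. Selinger, Topological characterization of canonical Thurston obstructions, \emph{J. Mod. Dyn.} 7 (2013).

\bibitem[SW]{SW} W. Shen and Y. Wang, Primitive tuning via quasiconformal surgery, \emph{Israel J. Math.} 245 (2021).

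\bibitem[T]{T} Tan Lei, Matings of quadratic polynomials, \emph{Ergodic Theory Dynam. Systems} 12 (1992).

\end{thebibliography}

\end{document}
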